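\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\title{Distance preservers below the Coppersmith--Elkin bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cut}{cut}
\newcommand{\fund}{f_{\mathrm{und}}}
\newcommand{\fdag}{f_{\mathrm{dag}}}
\newcommand{\fdir}{f_{\mathrm{dir}}}

\begin{document}
\maketitle

\begin{abstract}
A distance preserver for $p$ pairs of vertices in a weighted $n$-vertex graph is a subgraph in which each of these pairs has its original distance. Coppersmith and Elkin proved that $O(n+\min\{n^{1/2}p,np^{1/2}\})$ edges suffice in undirected graphs. By their work and that of Bodwin, $O(n+\min\{n^{2/3}p,np^{1/2}\})$ edges suffice in directed graphs. It has been open whether these bounds are tight. We show that they are not tight for any $p=o(n^2/\log^{52}n)$ for which they are superlinear. For large $p$ we save a power of $n$. In particular, $n$ pairs can be preserved with $O(n^{19/13}\log^2 n)$ edges, in place of $O(n^{3/2})$.
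\end{abstract}

\section{Introduction}

Let $G$ be a directed or undirected graph on $n$ vertices with positive edge weights, and let $P$ be a set of $p$ ordered pairs of vertices, where $1\leq p\leq n^2$. A \emph{distance preserver} of $P$ is a subgraph of $G$ in which every pair of $P$ has the same distance as in $G$. Let $\fund(n,p)$ be the least number of edges that always suffices for a distance preserver when $G$ is undirected. Define $\fdag(n,p)$ and $\fdir(n,p)$ in the same way for directed acyclic graphs and for all directed graphs. Clearly, $\fund,\fdag\leq \fdir$.

Estimating these functions is a basic problem in graph sparsification, closely tied to spanners and hopsets (see the survey \cite{survey}). It was introduced by Coppersmith and Elkin \cite{CE06}, who proved the following bounds, except for the bound $n^{2/3}p$, which is due to Bodwin \cite{B21}.

\begin{theorem}\label{thm:old}
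We have
$$\fund(n,p),\ \fdag(n,p)=O(n+\min\{n^{1/2}p,\,np^{1/2}\})$$
and
$$\fdir(n,p)=O(n+\min\{n^{2/3}p,\,np^{1/2}\}).$$
\end{theorem}

The best known lower bound is $\Omega(n^{2/3}p^{2/3}+n)$, also from \cite{CE06}. It comes from point-line configurations in the plane. Better upper bounds are known for unweighted graphs \cite{BV21,B21,HXX25}. For weighted graphs, to the best of our knowledge, Theorem \ref{thm:old} has not been improved for any value of $p$.

There is a known reason for this. The proof of Theorem \ref{thm:old} uses only that unique shortest paths are \emph{consistent}: if two of them visit $u$ before $v$, then they agree between $u$ and $v$. For abstract consistent path systems the bounds cannot be improved (see \cite{BHT23,HXX25}). For example, the non-vertical lines of a finite affine plane, each ordered by the first coordinate, form $n$ consistent paths on $n$ vertices with about $n^{3/2}$ edges. Bodwin \cite{B19} found further configurations that unique shortest paths must avoid, but these have not led to a better bound. This leaves the following problem, which goes back to \cite{CE06}.

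\begin{problem}\label{prob}
Are the bounds of Theorem \ref{thm:old} tight when they are superlinear?
\end{problem}

We answer this question in the negative. Our first result adapts the method by which Sudakov and Tomon \cite{ST20} improved the bound $O(n^{2-1/t})$ to $o(n^{2-1/t})$ for the Tur\'an number of $K_{t,t}$-free bipartite graphs with degrees at most $t$ on one side.

\begin{theorem}\label{thm:littleo}
For every $\epsilon>0$ there is a constant $C$ such that, for all $n$ and $p$,
$$\fund(n,p),\ \fdag(n,p)\leq \epsilon n^{1/2}p+Cn\qquad\text{and}\qquad \fdir(n,p)\leq \epsilon n^{2/3}p+Cn.$$
\end{theorem}

When $p$ is large, we can save a power of $n$.

\begin{theorem}\label{thm:power}
We have
$$\fdir(n,p)=O\big((n^{12/13}p^{7/13}+np^{2/5})\log^2 n\big)$$
and
$$\fdag(n,p)=O\big((n^{4/5}p^{3/5}+np^{1/3})\log^2 n\big).$$
\end{theorem}

For $p=n^{\alpha}$, this is a polynomial improvement of Theorem \ref{thm:old} when $5/9<\alpha<2$ for directed graphs, when $3/4<\alpha<2$ for acyclic graphs, and when $11/12<\alpha<2$ for undirected graphs. Using Theorem \ref{thm:littleo} where the first term of the minimum in Theorem \ref{thm:old} is the smaller one, and Theorem \ref{thm:power} elsewhere, we get the following.

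\begin{corollary}\label{cor}
Let $p=o(n^2/\log^{52}n)$. If $p/n^{1/2}\to\infty$, then $\fund(n,p)$ and $\fdag(n,p)$ are $o(\min\{n^{1/2}p,np^{1/2}\})$. If $p/n^{1/3}\to\infty$, then $\fdir(n,p)=o(\min\{n^{2/3}p,np^{1/2}\})$.
\end{corollary}

The lower restrictions on $p$ are necessary, since a single path can have $n-1$ edges.

\section{The number of edges in a union of shortest paths}

\subsection{Preliminaries}

We begin by fixing the setting for both proofs and collecting the lemmas we need. Logarithms are natural, and $n\geq 2$. We write $d(u,v)$ for the distance from $u$ to $v$ in $G$.

Discard the pairs of $P$ that are not joined by a path. After a sufficiently small generic perturbation of the weights, all shortest paths of $G$ are unique, and each of them is also shortest for the original weights. Let $\pi_1,\dots,\pi_p$ be the shortest paths joining the pairs of $P$, each traversed from its first vertex to its last. Their union is a distance preserver, so it is enough to bound the number $m$ of its edges.

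An edge of this union is \emph{owned} by the path of smallest index containing it. A vertex $v$ is \emph{marked on $\pi_i$} if $\pi_i$ leaves $v$ along an edge owned by $\pi_i$. Thus $m$ is the total number of marks. Set $t=2$ if $G$ is undirected or acyclic, and $t=3$ otherwise. The next lemma is essentially the argument of \cite{CE06,B21}.

\begin{lemma}\label{lemma:marks}
The following hold.
\begin{enumerate}
\item[(i)] If $v$ is marked on two of the paths, then they leave $v$ along different edges.
\item[(ii)] Any $t$ of the paths have at most one common marked vertex.
\item[(iii)] Any $q$ of the paths carry at most $t(n+n^{1-1/t}q)$ marks in total.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because an edge has only one owner.

For (ii), let $u\neq v$ be marked on both $\pi$ and $\pi'$. If both paths visit $u$ first, then they agree between $u$ and $v$, contrary to (i). Hence they visit $u$ and $v$ in opposite orders. This cannot hold for every two of three paths, and it is impossible in an acyclic graph. In an undirected graph, it implies that $\pi$ and $\pi'$ share the subpath between $u$ and $v$, and that each of them owns an edge of it. But the path of larger index owns no shared edge.

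For (iii), let $D$ be the average, over all vertices $v$, of the number of the $q$ paths on which $v$ is marked. If $D\geq t$, then convexity and (ii) give $n(D/t)^t\leq \binom{q}{t}\leq q^t$. Thus $nD\leq\max\{tn,\,tn^{1-1/t}q\}$.
\end{proof}

To go beyond consistency, we use the following configuration of four paths. It is an instance of the obstructions of Bodwin \cite{B19}.

\begin{lemma}\label{lemma:four}
There are no four distinct paths $\sigma_1,\dots,\sigma_4$ among the $\pi_i$ and vertices $x,x',y,y',z,z'$ such that each path below contains the three listed vertices as distinct marked vertices, in the listed order:
$$\sigma_1: x,y,z,\qquad \sigma_2: x,y',z',\qquad \sigma_3: x',y,z',\qquad \sigma_4: x',y',z.$$
\end{lemma}

\begin{proof}
Suppose that there are. By the triangle inequality,
\begin{align*}
d(x,z)&\leq d(x,y')+d(y',z), & d(x,z')&\leq d(x,y)+d(y,z'),\\
d(x',z')&\leq d(x',y')+d(y',z'), & d(x',z)&\leq d(x',y)+d(y,z).
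\end{align*}
Splitting each left hand side at the middle listed vertex of its path gives exactly the eight terms on the right hand sides. So all four inequalities are equalities. By the first one, following $\sigma_2$ from $x$ to $y'$ and then $\sigma_4$ to $z$ gives the unique shortest path from $x$ to $z$. Hence $\sigma_1$ and $\sigma_2$ leave $x$ along the same edge, contrary to Lemma \ref{lemma:marks}(i).
\end{proof}

We will find this configuration using a standard combination of the regularity lemma and Ramsey's theorem, in the spirit of R\"odl \cite{R86}.

\begin{lemma}\label{lemma:k4}
For every $\beta>0$ there are $\gamma>0$ and $s_0$ with the following property. Let $G_1,G_2,G_3$ be graphs on the same set $W$ of $s\geq s_0$ vertices. Suppose that every $S\subset W$ with $|S|\geq\gamma s$ spans at least $\beta|S|^2$ edges in each $G_i$. Then there are distinct $w_1,\dots,w_4\in W$ such that
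$$w_1w_2,\,w_3w_4\in E(G_1),\qquad w_1w_3,\,w_2w_4\in E(G_2),\qquad w_1w_4,\,w_2w_3\in E(G_3).$$
\end{lemma}

\begin{proof}
Let $r=\max\{4,\lceil 1/\beta\rceil\}$, and let $R$ be the $8$-color Ramsey number of $K_r$. Let $\eta>0$ be sufficiently small with respect to $\beta$ and $R$. The multicolor regularity lemma (see \cite{KS96}) gives $T=T(\eta)$ such that, if $s$ is large, there are disjoint sets $V_1,\dots,V_k\subset W$ of the same size $N\geq s/(2T)$, where $1/\eta\leq k\leq T$, and all but at most $\eta k^2$ pairs $(V_a,V_b)$ are $\eta$-regular in all three graphs. Set $\gamma=1/(2T)$.

By Tur\'an's theorem, some $R$ of these sets are pairwise $\eta$-regular in all three graphs. Color each pair of them by the set of indices $i$ for which its density in $G_i$ is at least $\beta/2$. We obtain $r$ sets such that all pairs have the same color $I\subset\{1,2,3\}$. Let $S$ be their union, so $|S|=rN\geq\gamma s$. If $i\notin I$, then the number of edges of $G_i$ in $S$ is at most
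$$\frac{rN^2}{2}+\frac{r^2}{2}\cdot\frac{\beta}{2}N^2\leq\frac{3\beta}{4}|S|^2,$$
a contradiction. Hence $I=\{1,2,3\}$. Take four of the $r$ sets, and between each two of them keep the edges of the prescribed graph $G_i$. All six pairs are $\eta$-regular and have density at least $\beta/2$, so the counting lemma gives the required vertices.
\end{proof}

The last two lemmas are needed only for Theorem \ref{thm:power}. The first is the supersaturated form of the K\H{o}v\'ari--S\'os--Tur\'an theorem, which follows from two applications of convexity (see \cite{ES83}).

\begin{lemma}\label{lemma:supersat}
There are constants $C_1,c_1>0$ such that the following holds for $t\in\{2,3\}$. A bipartite graph with $N$ vertices in each part and $q\geq C_1N^{2-1/t}$ edges contains at least $c_1q^{t^2}N^{2t-2t^2}$ copies of $K_{t,t}$.
\end{lemma}

The second is a separator lemma. Call a sequence of distinct vertices \emph{geodesic} if they lie in this order on a shortest path of $G$. Its \emph{steps} are the ordered pairs of consecutive terms, and the \emph{length} of a step $(x,y)$ is $d(x,y)$. The proof uses region growing \cite{LR99,GVY96}, together with the choice between in-balls and out-balls made in directed low-diameter decompositions \cite{BNW22}. We choose the radius so that the bound does not depend on the weights.

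\begin{lemma}\label{lemma:separator}
There is an absolute constant $C_0$ such that the following holds. Let $U$ be a set of $N\geq 2$ vertices, and consider $q\geq 1$ geodesic sequences in $U$. Then $U$ can be partitioned into parts of size at most $3N/4$ such that at most $C_0q\log n$ steps, counted with multiplicity, have their ends in different parts.
\end{lemma}

\begin{proof}
In this proof, replace all infinite distances by one number larger than every finite distance. The triangle inequality remains valid. For $z,u\in U$, let $h_z(u)=d(z,u)+d(u,z)$. Let $R$ be the least number such that, for some $z\in U$, more than $N/2$ vertices $u\in U$ satisfy $h_z(u)\leq R$. Note that $R>0$. Fix such a $z$ and write $h=h_z$.

First, we cut off the vertices far from $z$. Consider one of the sequences, and let $u$ and $u'$ be its first and last terms with $h\leq 2R$, if there are any. The steps between them have total length
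$$d(u,u')\leq d(u,z)+d(z,u')\leq 4R.$$
Along a step, the function $d(z,\cdot)$ increases by at most the length of the step, and its values at $u$ and $u'$ lie in $[0,2R]$. Therefore, its total increase between $u$ and $u'$ is at most $4R$, and its total decrease is at most $6R$. The same holds for $d(\cdot,z)$, with increase and decrease exchanged. So the total variation of $h$ between $u$ and $u'$ is at most $20R$.

Choose $\rho\in[R,2R]$ uniformly at random, and let $S=\{u\in U:h(u)\leq\rho\}$. In each sequence, the expected number of steps with exactly one end in $S$ is at most $22$. Here we also count the step entering $u$ and the step leaving $u'$. Fix $\rho$ such that there are at most $22q$ such steps in all. Then $|U\setminus S|<N/2$, and the steps with both ends in $S$ have total length at most $A=4Rq$.

Next, we split $S$ into an ordered list of small parts, with few steps going backwards. For every $v\in U$, at least one of the balls
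$$\{u\in U:d(v,u)\leq R/3\}\qquad\text{and}\qquad\{u\in U:d(u,v)\leq R/3\}$$
has size at most $3N/4$. Otherwise, more than $N/2$ vertices would satisfy $h_v\leq 2R/3$, contrary to the choice of $R$.

Start with $X=S$, and repeat the following while $X$ is nonempty. Pick $v\in X$, and suppose that its first ball is small. For $0\leq r\leq R/3$, let $X_r=\{u\in X:d(v,u)\leq r\}$. Let $\cut(r)$ be the number of steps from $X_r$ to $X\setminus X_r$, and let
$$\vol(r)=\frac{A}{N}+\sum_{(x,y)}\min\{d(x,y),\,r-d(v,x)\},$$
where the sum is over the steps with $x\in X_r$ and $y\in X$. This function is continuous and piecewise linear, with values in $[A/N,\,A/N+A]$. By the triangle inequality, its right derivative is at least $\cut(r)$. Set $\lambda=3\log(N+1)/R$. Some $r\in[0,R/3]$ satisfies $\cut(r)\leq\lambda\vol(r)$, since otherwise $\vol(R/3)>(N+1)\vol(0)$. Remove $X_r$ from $X$, and place it as a part after all the remaining vertices. If it is the second ball of $v$ that is small, do the same with all directions reversed, and place the removed part before the remaining vertices.

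Every backward step inside $S$ is counted by $\cut(r)$ in some round. There are at most $N$ rounds, and each step contributes to the volume of at most one removed part. Hence there are at most $2\lambda A=24q\log(N+1)$ backward steps inside $S$. Append $U\setminus S$ as a last part. The total number $B$ of backward steps is then $O(q\log n)$.

Finally, merge consecutive parts as long as this keeps their sizes at most $3N/4$. At most three parts remain. A sequence with $b$ backward steps between these parts has at most $2+2b$ forward steps between them. So at most $3B+2q=O(q\log n)$ steps join different parts.
\end{proof}

\subsection{Overview of the proofs}

Consider the bipartite graph joining each path to its marked vertices. By Lemma \ref{lemma:marks}(ii), it contains no $K_{t,2}$ with $t$ vertices on the side of the paths. The bound $O(n+n^{1-1/t}p)$ is the K\H{o}v\'ari--S\'os--Tur\'an bound for this graph, and we want to show that it cannot be attained.

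Following Sudakov and Tomon \cite{ST20}, we restrict one side to a small set $W$, chosen so that the average neighborhood of a vertex on the other side has large constant size. Here $W$ consists of about $Kn^{1/t}$ paths. The $t$-tuples in $W$ with a common marked vertex then form a dense auxiliary hypergraph, which is a union of large cliques. Each of these cliques is degenerate, as all its edges are witnessed by the same vertex. As in \cite{ST20}, Ramsey's theorem and the regularity method produce a nondegenerate clique. We need more than this, because Lemma \ref{lemma:four} prescribes the order of the witnesses along each path. So we form three auxiliary graphs, one for each third of the paths, and show that all three are dense on every large subset of $W$. (Local density of this kind was also used by Conlon and Lee \cite{CL21}.) Lemma \ref{lemma:k4} then gives the forbidden configuration.

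For Theorem \ref{thm:power}, we enlarge the auxiliary hypergraph. Join the consecutive marked vertices of each path, and consider a copy of $K_{t,t}$ in the resulting graph. Its heaviest perfect matching determines $t$ paths. Any two of them can exchange their routes here at no extra total cost, just as if they had a common vertex. It follows that each $t$-tuple of paths arises at most once. On the other hand, Lemma \ref{lemma:separator} shows that many of the edges lie in small blocks, which forces many copies of $K_{t,t}$.

\subsection{The proof of Theorem \ref{thm:littleo}}

Let $0<\epsilon<1$. We show that $m\leq\epsilon n^{1-1/t}p+Cn$ for some $C=C(\epsilon)$. We may assume that $\epsilon n^{1-1/t}\geq 12$, since otherwise $n$ is bounded in terms of $\epsilon$ and we can use $m\leq n^2$.

Call a path \emph{long} if it has at least $\epsilon n^{1-1/t}$ marked vertices. Let $\beta=(\epsilon/4t)^t$, let $\gamma$ and $s_0$ be given by Lemma \ref{lemma:k4}, and set $K=\max\{s_0,\,4t/(\epsilon\gamma)\}$. It is enough to show that there are fewer than $Kn^{1/t}$ long paths. Indeed, by Lemma \ref{lemma:marks}(iii), the long paths then carry at most $t(K+1)n$ marks, while the other paths carry at most $\epsilon n^{1-1/t}p$.

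Suppose, to the contrary, that there is a set $W$ of $s=\lceil Kn^{1/t}\rceil$ long paths. Let
$$\ell=\lfloor\epsilon n^{1-1/t}/3\rfloor\geq\epsilon n^{1-1/t}/4.$$
For $\pi\in W$, let $M_1(\pi)$ be the set of its first $\ell$ marked vertices, $M_2(\pi)$ the set of the next $\ell$, and $M_3(\pi)$ the set of the $\ell$ after those. For $i=1,2,3$, let $G_i$ be the graph on $W$ in which distinct $\pi$ and $\pi'$ are adjacent if $M_i(\pi)\cap M_i(\pi')\neq\emptyset$.

\begin{claim}\label{claim:dense}
Every $S\subset W$ with $|S|\geq\gamma s$ spans at least $\beta|S|^2$ edges in each $G_i$.
\end{claim}

\begin{proof}
For a vertex $v$ of $G$, let $a(v)$ be the number of $\pi\in S$ with $v\in M_i(\pi)$. The average of $a(v)$ is
$$D=\frac{\ell|S|}{n}\geq\frac{\epsilon|S|}{4n^{1/t}}\geq\frac{\epsilon\gamma K}{4}\geq t.$$
By convexity,
$$\sum_v\binom{a(v)}{t}\geq n\left(\frac Dt\right)^t\geq\beta|S|^t.$$
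The left hand side counts $t$-element subsets of $S$ that are cliques in $G_i$. By Lemma \ref{lemma:marks}(ii), no subset is counted twice. Each edge lies in at most $|S|^{t-2}$ such subsets, and the claim follows.
\end{proof}

By Claim \ref{claim:dense} and Lemma \ref{lemma:k4}, there are distinct $\sigma_1,\dots,\sigma_4\in W$ and vertices
\begin{align*}
x&\in M_1(\sigma_1)\cap M_1(\sigma_2), & y&\in M_2(\sigma_1)\cap M_2(\sigma_3), & z&\in M_3(\sigma_1)\cap M_3(\sigma_4),\\
x'&\in M_1(\sigma_3)\cap M_1(\sigma_4), & y'&\in M_2(\sigma_2)\cap M_2(\sigma_4), & z'&\in M_3(\sigma_2)\cap M_3(\sigma_3).
\end{align*}
On each path, $M_1$ precedes $M_2$ and $M_2$ precedes $M_3$. So this is the configuration excluded by Lemma \ref{lemma:four}, and the proof is complete. \qed

\subsection{The proof of Theorem \ref{thm:power}}

Here $G$ is directed, with $t=2$ if it is acyclic and $t=3$ otherwise. We may assume that $m>p$.

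A \emph{segment} of a path $\pi_i$ is an ordered pair $(u,v)$ of consecutive marked vertices of $\pi_i$, and its \emph{length} is $d(u,v)$. The shortest path from $u$ to $v$ starts with an edge owned by $\pi_i$. Hence a segment belongs to only one path, and there are at least $m-p$ segments. Moreover, a path has at most one segment starting at any given vertex. Therefore,
\begin{itemize}
\item[$(*)$] if $(u,v)$ and $(u,v')$ are distinct segments, then the shortest paths from $u$ to $v$ and from $u$ to $v'$ start with different edges.
\end{itemize}

For $U\subset V(G)$, let $e(U)$ be the number of segments with both ends in $U$, and let $q(U)\leq p$ be the number of paths having such a segment.

\begin{claim}\label{claim:blocks}
There is a partition of $V(G)$ into blocks $U$ such that $M=\sum_U q(U)$ satisfies $m-p=O(M\log^2n)$.
\end{claim}

\begin{proof}
Let $L=\lceil\log n/\log(4/3)\rceil$ and $\Lambda=2C_0L\log n$. Start with the single block $V(G)$. As long as some block $U$ has $e(U)>\Lambda q(U)$, split it as follows. For each of the $q(U)$ paths with a segment inside $U$, list all its marked vertices that lie in $U$, in order. This gives $q(U)$ geodesic sequences, and every segment inside $U$ is one of their steps. By Lemma \ref{lemma:separator}, we can split $U$ into parts of size at most $3|U|/4$ while separating the ends of at most $C_0q(U)\log n<e(U)/(2L)$ segments.

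The splitting has at most $L$ generations, and the blocks of one generation are disjoint. So at least half of the segments lie inside the final blocks. Every final block satisfies $e(U)\leq\Lambda q(U)$, and hence $m-p\leq 2\Lambda M$.
\end{proof}

In each block $U$, choose one segment inside $U$ from each of the $q(U)$ paths that have one. Let $H_U$ be the bipartite graph on two copies of $U$ in which $u$ in the first copy is joined to $v$ in the second if $(u,v)$ is a chosen segment. Then $H_U$ has $q(U)$ edges, and they belong to different paths.

\begin{claim}\label{claim:copies}
The graphs $H_U$ contain at most $p^t$ copies of $K_{t,t}$ in total.
\end{claim}

\begin{proof}
In each copy, fix a perfect matching of maximum total length. Assign to the copy the set of $t$ paths to which the segments of this matching belong. This set and the block together determine the matching, and so the copy. It is thus enough to show that two copies in different blocks cannot be assigned the same set.

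Suppose that they are. Each of the $t$ paths then has one segment in each of the two matchings. These two segments are vertex-disjoint, so one of them precedes the other on the path. Take two of the paths, $\pi$ and $\pi'$. Let $(v,x)$ and $(v',x')$ be their segments in the first matching, and let $(y,z)$ and $(y',z')$ be their segments in the second. Since both matchings lie in copies of $K_{t,t}$, the pairs $(v,x')$, $(v',x)$, $(y,z')$ and $(y',z)$ are segments too.

We can choose $\pi$ and $\pi'$ so that they traverse the two matchings in the same order. For $t=3$, this follows from the pigeonhole principle. For $t=2$, suppose, say, that $(v,x)$ precedes $(y,z)$ on $\pi$, while $(y',z')$ precedes $(v',x')$ on $\pi'$. Then there is a directed closed walk through $v',x,y,z',v'$, which is impossible as $G$ is acyclic.

We may therefore assume that $\pi$ visits $v,x,y,z$ and that $\pi'$ visits $v',x',y',z'$, in these orders. By the maximality of the two matchings,
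\begin{align*}
d(v,x')+d(v',x)&\leq d(v,x)+d(v',x'),\\
d(y,z')+d(y',z)&\leq d(y,z)+d(y',z').
\end{align*}
Consequently,
\begin{align*}
d(v,z)+d(v',z')&\leq\big[d(v,x')+d(x',y')+d(y',z)\big]+\big[d(v',x)+d(x,y)+d(y,z')\big]\\
&\leq\big[d(v,x)+d(x,y)+d(y,z)\big]+\big[d(v',x')+d(x',y')+d(y',z')\big]\\
&=d(v,z)+d(v',z').
\end{align*}
The first inequality is the sum of two triangle inequalities, so both of them are equalities. In particular, the unique shortest path from $v$ to $z$ begins with the shortest path from $v$ to $x'$. As it is a subpath of $\pi$, it also begins with the shortest path from $v$ to $x$. Since $x\neq x'$, this contradicts $(*)$.
\end{proof}

It remains to count the copies from below. Call a block $U$ \emph{good} if $|U|\leq 2nq(U)/M$. The other blocks contribute at most $\sum_U M|U|/(2n)\leq M/2$ to the sum defining $M$, so the good blocks contribute at least $M/2$.

Suppose that $M\geq C_2np^{(t-1)/(2t-1)}$, where $C_2$ is a sufficiently large absolute constant. Then every good block satisfies
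$$|U|^{2-1/t}\leq\left(\frac{2n}{M}\right)^{2-1/t}p^{1-1/t}q(U)\leq\frac{q(U)}{C_1}.$$
By Lemma \ref{lemma:supersat}, the number of copies of $K_{t,t}$ in $H_U$ is at least
$$c_1q(U)^{t^2}|U|^{2t-2t^2}\geq c_1q(U)^{2t-t^2}\left(\frac{M}{2n}\right)^{2t(t-1)}\geq c_1q(U)\,p^{-(t-1)^2}\left(\frac{M}{2n}\right)^{2t(t-1)},$$
where the last step uses $q(U)\leq p$. Summing over the good blocks and applying Claim \ref{claim:copies}, we get
$$p^t\geq\frac{c_1M}{2}\,p^{-(t-1)^2}\left(\frac{M}{2n}\right)^{2t(t-1)},$$
that is, $M^{2t^2-2t+1}=O(n^{2t^2-2t}p^{t^2-t+1})$.

Whether or not our assumption on $M$ holds, we conclude that $M=O(n^{4/5}p^{3/5}+np^{1/3})$ if $t=2$, and that $M=O(n^{12/13}p^{7/13}+np^{2/5})$ if $t=3$. By Claim \ref{claim:blocks}, we have $m=O(p+M\log^2n)$. Since $p\leq n^2$, the term $p$ is at most $n^{4/5}p^{3/5}$ and at most $n^{12/13}p^{7/13}$. This completes the proof. \qed

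\section{Concluding remarks}

Corollary \ref{cor} answers Problem \ref{prob} except when $p$ is within a polylogarithmic factor of $n^2$. It does not determine the order of magnitude of the three functions, and it remains open whether the lower bound $\Omega(n^{2/3}p^{2/3}+n)$ is sharp. For $p=n$, we now have
$$\Omega(n^{4/3})\leq\fund(n,n)\leq\fdir(n,n)=O(n^{19/13}\log^2n)\quad\text{and}\quad\fdag(n,n)=O(n^{7/5}\log^2n).$$

The constant $C$ in Theorem \ref{thm:littleo} comes from the regularity lemma, so it grows very quickly as $\epsilon\to0$. It would be interesting to save a power of $n$ in $\fund(n,n^{\alpha})$ for every $\alpha>1/2$. The proof of Theorem \ref{thm:power} does not give this, because for small $p$ the graphs $H_U$ may be too sparse to contain $K_{t,t}$.

Finally, our polynomial bound for undirected graphs is simply the one for directed graphs. We do not know how to take $t=2$ in Claim \ref{claim:copies} in the undirected case. The obstacle is that two shortest paths can run close to each other in opposite directions and share many copies of $K_{2,2}$.

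\end{document}
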